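\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\title{Walsh--Hadamard Rigidity with\\ Exponentially Small Advantage}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a matrix of rank $r$ over $\F_3$ agrees with the
$2^n\times2^n$ Walsh--Hadamard matrix on at most a fraction
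$1/2+2^{-\Omega(\min\{n/\log^2r,\,n^{1/5}\})}$ of its entries. The exponent is
optimal up to a constant factor when $n^{2/5}\le\log r\le\sqrt n$. With a
polylogarithmic loss in the exponent, the bound holds over every field of
characteristic other than two. Like the recent constant-error bounds at these
ranks, the proof uses OpenAI's theorem on planar spectral points.
\end{abstract}

\section{Introduction}\label{sec:intro}

The rigidity $R_A^F(r)$ of a matrix $A$ over a field $F$ is its Hamming
distance from the matrices of rank at most $r$. Valiant~\cite{Val77} defined it
in order to study linear circuits. Razborov~\cite{Raz89,Wun12} showed that
rigidity at moderate ranks gives lower bounds against $\mathrm{PH}^{cc}$, the
polynomial hierarchy of communication complexity. We study the Walsh--Hadamard
matrix
$$
 H_n[x,y]=(-1)^{x\cdot y},\qquad x,y\in\F_2^n,\qquad N=2^n.
$$
A constant matrix is already correct on half of its entries. We ask how large an
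\emph{advantage} $1/2-R_{H_n}^F(r)/N^2$ can be gained with rank $r$.

Alman and Liang~\cite{AL25} showed that the advantage over $\F_3$ is
$2^{-\Omega(n)}$ when $r$ is a small multiple of $n$. Alman~\cite{Alm26} reached
rank $n^2/80$ with the bound $R_{H_n}^{\F_3}(r)>N^2/100$; see
also~\cite{Char26}. Much larger ranks became accessible through OpenAI's work on
the asymptotic spectrum of tensors~\cite{Ope26}. Using it, Cao, Qi and
Wang~\cite{CQW26} proved $R_{H_n}^F(2^{\sqrt n})>N^2/512$ for $n\ge100$ in every
characteristic other than two, which places Inner Product outside
$\mathrm{PH}^{cc}$. Kominers and Thaler also obtained this separation
(see~\cite[Section~1.1]{Wun26}). Over $\F_3$, Cao, Qi and Wang further showed that
each fixed error below $1/2$ requires rank $2^{\Theta(\sqrt n)}$. They approach
error $1/2$ by a majority vote among translates of the approximating matrix. The
logarithm of the rank is multiplied by the number of votes, so this method can
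rule out only an advantage that is inverse polynomial in $n$.

We show that the advantage is exponentially small.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, for all $n,r\ge2$,
$$
 R_{H_n}^{\F_3}(r)\ge\left(\frac12-2^{-c\mu}\right)N^2,
 \qquad\text{where}\quad
 \mu=\min\left\{\frac{n}{\log^2r},\,n^{1/5}\right\}.
$$
The same bound holds over every field of characteristic three. Over every field
of characteristic other than two, it holds with $\mu/\log^7n$ in place of $\mu$.
\end{theorem}

For example, rank $2^{n^{2/5}}$ over $\F_3$ requires changing
$(1/2-2^{-\Omega(n^{1/5})})N^2$ entries. We know of no earlier bound, for any
family constructible in polynomial time, that combines rank $n^{\omega(1)}$ with
advantage $n^{-\omega(1)}$. For error close to $1/2$ in constructions with an
$\mathrm{NP}$ oracle, see~\cite{CL21,HV21}.

A matching construction follows by combining the upper bound of~\cite{CQW26}
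with the amplification idea of~\cite{AL25}.

\begin{proposition}\label{prop:upper}
For large $n$ and $n^3\le r\le2^{\sqrt n}$, we have
$R_{H_n}^{\F_3}(r)\le(1/2-2^{-O(n/\log^2r)})N^2$.
\end{proposition}

The two results give
\begin{equation}\label{eq:tight}
 R_{H_n}^{\F_3}(r)=\left(\frac12-2^{-\Theta(n/\log^2r)}\right)N^2
 \qquad\text{for }n^{2/5}\le\log r\le\sqrt n.
\end{equation}
We expect \eqref{eq:tight} to hold down to $r=n^3$, but we do not prove this. We
also do not reach the much smaller advantage that Alman and Liang consider at
rank $n^{1+\varepsilon}$.

Theorem~\ref{thm:main} makes the separation from $\mathrm{PH}^{cc}$ an
average-case one. By the Razborov--Smolensky approximation (see the proof
of~\cite[Corollary~1.4]{CQW26}), a depth-$h$ formula of quasipolynomial size on
rectangles agrees with a matrix of rank $2^{n^{1/3+o(1)}}$ over $\F_3$ outside a
$2^{-n^{1/(3h)}}$ fraction of inputs. Hence each function in $\mathrm{PH}^{cc}$
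agrees with Inner Product on at most a $1/2+2^{-n^{\Omega(1)}}$ fraction of
inputs.

We use two results from recent preprints without reproving them. One is the
existence of planar spectral points, stated as Theorem~\ref{thm:plane}. The other
is the upper bound of~\cite{CQW26}, stated in Subsection~\ref{subsec:blocks}.

\paragraph*{Notation}
Logarithms have base two, and implicit constants are absolute. Extending the
field cannot increase rigidity, so in Sections~\ref{sec:lattice}--\ref{sec:exist}
we take $F$ algebraically closed and of characteristic other than two. In
Sections~\ref{sec:lattice} and~\ref{sec:main}, matrices are treated as functions
and are multiplied entrywise. The indicator of a set $E$ is $1_E$. For a family
$(u_i)$ we write $u_T=\prod_{i\in T}u_i$.

\section{The organizing lattice}\label{sec:lattice}

The proof takes place in a lattice that is moved only slightly by a prescribed
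collection of low-rank matrices, but is moved far by a large Walsh--Hadamard
matrix.

We use linear algebra with real-valued dimensions. Our \emph{spaces} form a class
of functors to $F$-vector spaces, constructed in Section~\ref{sec:exist}, and maps
between them are natural transformations. The class is closed under finite direct
sums, kernels, images and cokernels, and therefore under sums and intersections
of subspaces. All these operations are computed pointwise, so inclusions and
exactness can be checked on elements. Each space has a dimension in $[0,\infty)$,
and dimension is additive on short exact sequences. We will never choose a basis
or a complement in such a space.

Let $G=\F_2^\nu$ and $\Omega=G\times G$. Let $V$ be a space on which the algebra
$F^\Omega$ acts, with $\dim(1_EV)=|E|/|\Omega|$ for all $E\subseteq\Omega$. A
\emph{lattice} is a subfunctor $\Gamma\subseteq V((t))$ with
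$t\Gamma\subseteq\Gamma$ such that, for some $a$,
$$
 t^aV[[t]]\subseteq\Gamma\subseteq t^{-a}V[[t]]
$$
and $\Gamma/t^aV[[t]]$ is a space. For $\Gamma\subseteq\Gamma'$ put
$[\Gamma':\Gamma]=\dim(\Gamma'/\Gamma)$. Define the degree by $\deg V[[t]]=0$ and
$\deg\Gamma'-\deg\Gamma=[\Gamma':\Gamma]$. An invertible operator preserves
indices, so it shifts all degrees by the same amount. In particular
$\overline\Gamma=\Gamma/t\Gamma$ has dimension $1$. Lattices in $1_EV((t))$ are
defined in the same way, and for them $\dim\overline\Gamma=|E|/|\Omega|$.

For an operator $Z$ on $V((t))$, set
$$
 \partial_\Gamma(Z)=[\Gamma+Z\Gamma:\Gamma].
$$
If $Z\Gamma\subseteq\Gamma$, we also set
$\rk_\Gamma(Z)=\dim Z\overline\Gamma=\partial_\Gamma(t^{-1}Z)$. A matrix
$Z\in F^\Omega$ has \emph{cost at most $a$} on $\Gamma$ if
$t^aZ\Gamma\subseteq\Gamma$, where $a\ge0$ is an integer. Cost bounds add under
products, and a linear combination costs no more than its most expensive term. We
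will use the following facts:
\begin{gather}
 \partial_\Gamma(Z+Z')\le\partial_\Gamma(Z)+\partial_\Gamma(Z'),\qquad
 \partial_\Gamma(Z)\le a\Pr[Z\ne0]\ \text{ if $Z$ has cost at most $a$},
 \label{eq:sparse}\\
 |\partial_{\Gamma'}(Z)-\partial_\Gamma(Z)|\le[\Gamma':\Gamma]
 \qquad\text{if }\Gamma\subseteq\Gamma'.\label{eq:lip}
\end{gather}
For the second inequality in \eqref{eq:sparse}, note that
$(\Gamma+Z\Gamma)/\Gamma$ is a quotient of $Z\Gamma/t^aZ\Gamma$. For
\eqref{eq:lip}, note that
$0\le[\Gamma'+Z\Gamma':\Gamma+Z\Gamma]\le2[\Gamma':\Gamma]$.

\begin{lemma}[A lattice for low-rank matrices]\label{lem:lattice}
There is an absolute constant $\eta>0$ with the following property. Let
$\nu,d,B$ be positive integers with $d\le\eta\sqrt\nu/400$, and put
$R=B\lfloor\sqrt\nu/(80d)\rfloor$. Given a family of at most $2^d$ subspaces of
$F^G$, there are a space $V$ as above and a lattice $\Lambda_0$ on which:
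\begin{enumerate}
\item[(a)] every matrix has cost at most $R$;
\item[(b)] for each integer $i\ge1$, a matrix whose rows lie in a member of the
family of dimension at most $2^{di}$ has cost at most $Bi$;
\item[(c)] $\partial_{\Lambda_0}(H_\nu)\ge\eta R$.
\end{enumerate}
\end{lemma}

We apply the lemma with $\nu$ much larger than $n$, and split the $\nu$
coordinates into blocks. Subsection~\ref{subsec:single} shows that a typical
block moves the lattice far. Subsection~\ref{subsec:decouple} modifies the
lattice so that randomly chosen blocks do not interfere with one another.
Subsections~\ref{subsec:xor} and~\ref{subsec:combine} then prove an XOR lemma for
these blocks. Lemma~\ref{lem:lattice} itself is proved in
Section~\ref{sec:exist}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Suppose that a matrix $L$ of rank at most $r$ agrees with $H_n$ on a fraction
$1/2+\varepsilon$ of its entries. Put $d=\lceil\max\{\log r,n^{2/5}\}\rceil$.

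\subsection{Blocks and parameters}\label{subsec:blocks}

Fix $\zeta,\kappa\ge2$ such that the following holds for all $\ell\le n$ and
$u\ge1$: some matrix of rank at most $2^{\zeta\sqrt{\ell u}}$, with at most
$\kappa$ distinct entries, differs from $H_\ell$ on at most a $2^{-u}$ fraction of
entries. In characteristic three, \cite[Lemma~4.1]{CQW26} applied to the bits
$x_iy_i$ gives $\zeta=O(1)$ and $\kappa=3$. Over any field we may take
$\zeta=O(\log n)$ and $\kappa=n+1$, by interpolating on the $O(\sqrt{\ell u})$
likely values of the integer $\sum_ix_iy_i$, as in~\cite{AW17}.

Let $C_0,C_2,C_1$ be large absolute integer constants, chosen in this order, and
set
$$
 u_0=\lceil C_0\log(\kappa\zeta)\rceil,\qquad \lambda=\zeta^2u_0,\qquad
 \ell=\lceil C_1\lambda d^2\rceil,\qquad k=\lfloor n/\ell\rfloor.
$$
We will prove
\begin{equation}\label{eq:goal}
 \varepsilon\le O(\lambda)\,2^{-\Omega(k/\lambda)}.
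\end{equation}
This implies the theorem. Indeed, $k+1=\Omega(\mu/\lambda)$, and $\lambda$ is
$O(1)$ in characteristic three and $O(\log^3n)$ in general. The factor
$O(\lambda)$ can be absorbed because the theorem is trivial when its exponent is
at most $1$ in absolute value.

We may assume $k\ge1$ and $\varepsilon\ge2^{-k}$. Then
$1\le k\le n^{1/5}/C_1$, so $n$ is large. Put
$$
 M=4^{k+1}n,\qquad B_0=8k4^k,\qquad B=kB_0,\qquad
 \delta=(2^kn)^{-5},\qquad m=(2^kn)^{C_2},\qquad \nu=m\ell.
$$
For uniform $a,b\in\F_2^n$, the translate
$(-1)^{a\cdot y+b\cdot x+a\cdot b}L[x+a,y+b]$ has rank at most $r$ and is wrong at
any fixed entry with probability $1/2-\varepsilon$~\cite{AW17}. By Hoeffding's
inequality and a union bound, there are $M$ translates such that
\begin{equation}\label{eq:translates}
 \text{at each entry, at most $(1-\varepsilon)M/2$ of them differ from $H_n$.}
\end{equation}

Split the $\nu$ coordinates into $m$ blocks of length $\ell$. Let
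$h_j\in F^\Omega$ be $H_\ell$ evaluated on block $j$, so that
$H_\nu=h_1\cdots h_m$. For $1\le u\le2\ell+1$, let $h_j^{(u)}$ be its
approximation with error at most $2^{-u}$. Necessarily $h_j^{(2\ell+1)}=h_j$.
Apply Lemma~\ref{lem:lattice} to the row spaces of the following matrices:
\begin{itemize}
\item every $h_j$ and every $h_j^{(u)}$;
\item for each set of at most $k$ blocks, the $M$ translates evaluated on those
blocks, with the inputs padded by zeros to length $n$.
\end{itemize}
There are at most $m(2\ell+2)+(m+1)^kM=2^{O(C_2k(k+\log n))}$ of them. This is at
most $2^d$ when $C_1$ is large, and it is the reason for requiring
$d\ge n^{2/5}$. The condition on $\nu$ holds since $\sqrt\nu\ge d\sqrt m$.

Call a lattice \emph{admissible} if it satisfies (a) and (b). On such a lattice
each translate has cost at most $B$. Since $H_\ell$ is invertible, every function
of a single block has cost at most $B\ell$.

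\subsection{A single block moves the lattice}\label{subsec:single}

\begin{lemma}[Hardness of one block]\label{lem:single}
Let $\Gamma$ be admissible with $\partial_\Gamma(H_\nu)\ge\eta R/2$. There is an
integer $b$ with $5B<b\le2Bn$ such that
$$
 \E_{j\in[m]}\bigl[\partial_\Gamma(t^{b-1}h_j)-\partial_\Gamma(t^bh_j)\bigr]\ge\rho,
 \qquad\text{where }\rho=\Omega(1/\lambda).
$$
\end{lemma}

\begin{proof}
Put $\sigma=B\sqrt\ell/d$, so that $R\ge\sigma\sqrt m/100$. Let
$z_j=(1-h_j)/2\in\{0,1\}$, and let $|z|$ be the number of $j$ with $z_j=1$. The
matrix $z_j^{(u)}=(1-h_j^{(u)})/2$ has cost at most
$$
 w_u=B\lceil\zeta\sqrt{\ell u}/d\rceil\le2\zeta\sigma\sqrt u.
$$
We first compute $H_\nu=(-1)^{|z|}$ cheaply on each short interval of values of
$|z|$. Recall that on $D+1$ consecutive values, any function of a sum of bits
agrees with a linear combination of the elementary symmetric polynomials of degree
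at most $D$ in those bits. This holds over every field~\cite[Lemma~3.1]{AW15}.

For $u_0\le u\le2\ell$ and attained values $v\ne v'$, let $c_{u,v,v'}$ count the
$j$ with $z_j^{(u)}=v$ and $z_j^{(u+1)}=v'$. This count is a sum of independent
bits, and its variance is at most $2^{1-u}m$. By Lagrange interpolation, each of
these bits has cost at most $2\kappa w_{u+1}$. Call an input \emph{typical} if
every $c_{u,v,v'}$ is within $2^{-u/4}\sqrt m$ of its mean. By Chebyshev's
inequality, the fraction of atypical inputs is
$O(\kappa^22^{-u_0/2})\le\eta/8$. On typical inputs, the indicator that all
counts have prescribed values agrees with a matrix of cost at most
$$
 \sum_{u\ge u_0}\kappa^2\cdot2^{1-u/4}\sqrt m\cdot2\kappa w_{u+1}
 =O\bigl(\kappa^3\zeta\sqrt{u_0}\,2^{-u_0/4}\bigr)\sigma\sqrt m\le\eta R/16.
$$
Both estimates use that $C_0$ is large. As power series in $\theta$,
$$
 \prod_j(1+\theta z_j)=\prod_j\bigl(1+\theta z_j^{(u_0)}\bigr)
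 \prod_{u,v,v'}\left(\frac{1+\theta v'}{1+\theta v}\right)^{c_{u,v,v'}}.
$$
Thus, once the counts are fixed, an elementary symmetric polynomial in the $z_j$
equals a polynomial of no larger degree in the $z_j^{(u_0)}$. Take
$W=\lceil\eta\sqrt{m/\lambda}/3200\rceil$, so that $(W-1)w_{u_0}\le\eta R/16$.
Summing over the possible counts, we obtain for each interval of $W$ values of
$|z|$ a matrix of cost at most $R_1=\lfloor\eta R/8\rfloor$ that equals $H_\nu$ on
the typical inputs in that interval.

Let $E_i=\{|z|\ge i\}$ for $1\le i\le m$. Fix a residue $o$ modulo $W$. The sets
$E_i$ with $i\equiv o$ cut the values of $|z|$ into intervals of length at most
$W$. Let $Z$ equal the matrix just constructed on each interval. The lattice
$\Gamma'=\Gamma+\sum_{i\equiv o}1_{E_i}\Gamma$ contains the projection of $\Gamma$
to each interval, so $Z\Gamma\subseteq t^{-R_1}\Gamma'$. By \eqref{eq:sparse}
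and (a),
$$
 \frac{\eta R}2\le\partial_\Gamma(H_\nu-Z)+\partial_\Gamma(Z)
 \le\frac{\eta R}8+R_1+\sum_{i\equiv o}\partial_\Gamma(1_{E_i}).
$$
Summing over $o$ gives $\sum_i\partial_\Gamma(1_{E_i})\ge W\eta R/4$.

Next, the function $\phi(E)=\deg(1_E\Gamma)$ is submodular. Indeed,
$\phi(E\cup E')-\phi(E')$ is the degree of the kernel of
$1_{E\cup E'}\Gamma\to1_{E'}\Gamma$. This kernel is contained in the kernel of
$1_E\Gamma\to1_{E\cap E'}\Gamma$, whose degree is $\phi(E)-\phi(E\cap E')$. Hence
$\partial_\Gamma(1_E)=\phi(E)+\phi(\Omega\setminus E)-\phi(\Omega)$ is submodular
too. Sorting the sets $\{z_j=1\}$, by repeatedly replacing two sets with their
union and intersection, produces the sets $E_i$. Since
$\partial_\Gamma(z_j)=\partial_\Gamma(h_j)$, we conclude that
$$
 \E_j\partial_\Gamma(h_j)\ge\frac{W\eta R}{4m}\ge\psi:=\frac{c_1\sigma}{\sqrt\lambda},
$$
where $c_1>0$ depends only on $\eta$.

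For large $C_1$ we have $5B\le\psi/4$, so
$\E_j\partial_\Gamma(t^{5B}h_j)\ge3\psi/4$. On the other hand, writing
$h_j-h_j^{(u_0)}$ as a telescoping sum and using \eqref{eq:sparse} gives
$$
 \partial_\Gamma(t^{w_{u_0}}h_j)\le\sum_{u\ge u_0}2^{1-u}w_{u+1}
 =O(2^{-u_0}\sigma\sqrt\lambda)\le\psi/4.
$$
Therefore some $b$ with $5B<b\le w_{u_0}$ has average decrement at least
$\psi/(2w_{u_0})\ge c_1/(4\lambda)$. Finally,
$w_{u_0}\le2\sigma\sqrt\lambda\le2Bn$ because $\lambda\le\ell\le n$.
\end{proof}

\subsection{Decoupling the blocks}\label{subsec:decouple}

A \emph{multiplier} is a function $\Omega\to\{\pm t^a:a\in\mathbb Z\}$. A
\emph{formula} $\cG$ of size $s$ builds a lattice $\cG\Gamma$ from $s$ copies of
$\Gamma$ by sums, intersections and multiplication by multipliers, using each
copy once. Multipliers commute with matrices, so formulas preserve admissibility.

For a finite set $\cE$ of multipliers containing $1$, put
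$$
 \cE\Gamma=\sum_{u\in\cE}u\Gamma,\qquad \Psi_\cE(\Gamma)=[\cE\Gamma:\Gamma].
$$
We have $\Psi_\cE(u\Gamma)=\Psi_\cE(\Gamma)$ for every multiplier $u$. The identity
$\deg(\Gamma+\Gamma')+\deg(\Gamma\cap\Gamma')=\deg\Gamma+\deg\Gamma'$ gives
\begin{equation}\label{eq:defect}
 \Psi_\cE(\Gamma)+\Psi_\cE(\Gamma')-\Psi_\cE(\Gamma+\Gamma')
 -\Psi_\cE(\Gamma\cap\Gamma')
 =[\cE\Gamma\cap\cE\Gamma':\cE(\Gamma\cap\Gamma')]\ge0.
\end{equation}

A \emph{test} is a pair of independent, finitely supported random objects
$(\cE,\cG)$ of the following kind. The set $\cE$ contains $1$, and each of its
elements is $t^a$, with $a\ge-1$, times a product of at most $k$ of the $h_j$. The
formula $\cG$ has size at most $100^k$, and its multipliers together depend on at
most $k$ blocks. For such an $\cE$ and an admissible $\Gamma$, we have
$0\le\Psi_\cE(\Gamma)\le1+kB\ell\le P:=2Bn$.

\begin{lemma}[Decoupling]\label{lem:decouple}
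For any list of at most $Q=(2^kn)^8$ tests, there is an admissible lattice
$\Lambda$ with $\partial_\Lambda(H_\nu)\ge\eta R/2$ such that every test in the
list satisfies
$$
 \E\,|\Psi_\cE(\cG\Lambda)-\Psi_\cE(\Lambda)|\le\delta.
$$
\end{lemma}

\begin{proof}
A formula of size $s$ has $s-1$ binary gates. At each sum gate, record the
intersection of its inputs, and at each intersection gate, record their sum.
Together with the output of the formula, this gives $s$ lattices. By
\eqref{eq:defect}, the average of $\Psi_\cE$ over them is at most its value on the
input lattice, for every $\cE$.

Starting from $\Lambda_0$, run the following process for
$T=100^kQ^2P^2/\delta^2$ steps. Choose a test uniformly from the list, sample its
formula, and move to a uniformly random one of the $s$ lattices just described.
Call the resulting lattices $\Lambda_i$. For fixed $\cE$, the sequence
$Y_i=P-\Psi_\cE(\Lambda_i)$ is a submartingale in $[0,P]$. Thus
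$\E(Y_{i+1}-Y_i)^2\le\E Y_{i+1}^2-\E Y_i^2$, and these terms sum to at most $P^2$.
A given test is chosen with probability at least $1/Q$, and the output of the
sampled formula is then chosen with probability at least $100^{-k}$. Since $\cE$
and $\cG$ are independent in each test,
$$
 \sum_{i<T}\ \sum_{\text{tests}}
 \E\bigl(\Psi_\cE(\cG\Lambda_i)-\Psi_\cE(\Lambda_i)\bigr)^2\le100^kQ^2P^2.
$$
Hence some outcome $\Lambda$ of some $\Lambda_i$ satisfies all the required
inequalities.

The multipliers used to reach $\Lambda$ depend on at most $Tk$ blocks. Partition
$\Omega$ according to the inputs in those blocks, and let
$\Lambda^*=\sum_E1_E\Lambda_0$, where $E$ ranges over the parts. Each $1_E$ has
cost at most $D=TBn$, so $t^D\Lambda^*\subseteq\Lambda_0\subseteq\Lambda^*$. By
induction on the gates,
$$
 t^Du\Lambda^*\subseteq\Lambda\subseteq u\Lambda^*
$$
for a multiplier $u$ that is a power of $t$ on each part. Indeed, a sum gate takes
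the smaller exponent on each part, and an intersection gate takes the larger.
Applying \eqref{eq:lip} twice gives $\partial_\Lambda(H_\nu)\ge\eta R-2D$. We have
$R\ge B\sqrt m/100$, while $T=(2^kn)^{O(1)}$ with an exponent independent of $C_1$
and $C_2$. So $2D\le\eta R/2$ when $C_2$ is large.
\end{proof}

We now introduce the randomness for the rest of the proof. Choose $k$ blocks
independently and uniformly, and call their sign matrices
$\chi_1,\ldots,\chi_k$. Independently, choose uniform integers
$$
 a_i\in\bigl(2B-iB_0,\;2B-(i-1)B_0\bigr]\qquad(1\le i\le k).
$$
Thus $2B\ge a_1>\cdots>a_k>B$.

Let $\alpha,\beta\subseteq[k]$ be disjoint. Suppose that a formula $\cG$ and a
multiplier $u$ are determined by $(\chi_i,a_i)_{i\in\alpha}$, and that a set $\cE$
and a multiplier $v$ are determined by $(\chi_i,a_i)_{i\in\beta}$. We allow all
four to depend also on one common $a_j$. Conditioning on $a_j$, and pairing $\cE$
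or $\cE\cup v\cE$ with $\cG$, $\cG+u\cG$ or $\cG\cap u\cG$, gives $6B_0$ tests,
provided the size conditions hold.

Subsection~\ref{subsec:combine} uses $O(2^kM^2+kBn)$ choices of this form. They
satisfy the size conditions and do not depend on the lattice, and they give fewer
than $Q$ tests in total. Fix $\Lambda$ from Lemma~\ref{lem:decouple} for this
list. Write $x\approx y$ when $\E|x-y|=O(\delta)$.

\begin{lemma}[Disjoint choices do not interfere]\label{lem:cross}
For each such choice, the lattices $\Gamma_0=\cG\Lambda$ and
$\Gamma=\cE\Gamma_0$ satisfy
\begin{gather}
 [\Gamma\cap u\Gamma:\cE(\Gamma_0\cap u\Gamma_0)]\approx0,\label{eq:c0}\\
 \partial_{\Gamma\cap u\Gamma}(v)\approx\partial_\Gamma(v)
 \approx\partial_{\cE\Lambda}(v),\label{eq:c1}\\
 \partial_{\Gamma+v\Gamma}(u)\approx\partial_{\Gamma\cap v\Gamma}(u)
 \approx\partial_\Gamma(u)\approx\partial_{\Gamma_0}(u).\label{eq:c2}
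\end{gather}
\end{lemma}

\begin{proof}
Equation \eqref{eq:c0} follows from \eqref{eq:defect}. For any lattice $\Gamma'$
we have $\partial_{\cE\Gamma'}(v)=\Psi_{\cE\cup v\cE}(\Gamma')-\Psi_\cE(\Gamma')$.
Using this for $\Lambda$, $\Gamma_0$ and $\Gamma_0\cap u\Gamma_0$, together with
\eqref{eq:c0} and \eqref{eq:lip}, proves \eqref{eq:c1}. Next,
$$
 \partial_\Gamma(u)-\partial_{\Gamma_0}(u)
 =\Psi_\cE(\Gamma_0+u\Gamma_0)-\Psi_\cE(\Gamma_0)\approx0.
$$
The same calculation with $\cE\cup v\cE$ handles $\Gamma+v\Gamma$. Finally,
$\deg(\Gamma\cap u\Gamma)=\deg(u\Gamma)-\partial_\Gamma(u)$. Computing the degree
of $\Gamma\cap u\Gamma\cap v\Gamma\cap uv\Gamma$ in two orders therefore gives
$$
 \partial_{\Gamma\cap v\Gamma}(u)-\partial_\Gamma(u)
 =\partial_{\Gamma\cap u\Gamma}(v)-\partial_\Gamma(v)\approx0.\qedhere
$$
\end{proof}

\subsection{Multiplying two sign matrices}\label{subsec:xor}

Let $u_i$ be $t^{b_i}$ times a sign matrix, where $b_i\ge1$ for $1\le i\le s$. Put
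$$
 \Gamma^*=\sum_{T\subseteq[s]}u_T\Gamma,\qquad \vartheta=u_1\cdots u_s,\qquad
 p_\Gamma(u_1,\ldots,u_s)=2^s\rk_{\Gamma^*}(\vartheta).
$$
Informally, $p_\Gamma$ is the probability that for every $i$, the $i$th sign
matrix moves the lattice by at least $b_i$. For an operator $Z$ preserving a
lattice $\Gamma$, we also define
$$
 \rk^{(e)}_\Gamma(Z)=[Z\Gamma+t^e\Gamma:tZ\Gamma+t^e\Gamma],
$$
so that $\rk^{(1)}=\rk$. If $1\le e\le\min_ib_i$, then
$\vartheta\Gamma^*+t^e\Gamma^*=\vartheta\Gamma+t^e\Gamma^*$, because
$u_i^2=t^{2b_i}$. Dividing by $\vartheta$ gives
$$
 \rk^{(e)}_{\Gamma^*}(\vartheta)
 =\Bigl[\Gamma:\Gamma\cap\Bigl(t\Gamma+t^e\sum_{T\ne\emptyset}u_T^{-1}\Gamma\Bigr)\Bigr].
$$
The case $e=1$ shows that $p_\Gamma$ is nonincreasing in each $b_i$. Since
$1+(e-1)|T|\ge e$ for $T\ne\emptyset$, the formula also gives
\begin{equation}\label{eq:shift}
 2^s\rk^{(e)}_{\Gamma^*}(\vartheta)\le p_\Gamma(t^{1-e}u_1,\ldots,t^{1-e}u_s).
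\end{equation}

The next lemma builds a lattice on which a product of two sign matrices is hard
wherever either factor is hard. It does not use decoupling.

\begin{lemma}[One XOR step]\label{lem:xor}
Let $h,h'$ be sign matrices, let $a\ge1$, and put $X=t^ah'$. Suppose that $\Gamma$
is preserved by $X$, by $t^{2a}h$ and by a multiplier $\vartheta$. Set
$$
 U=\vartheta X,\qquad Y=\vartheta t^{2a}h,\qquad \pi_\pm=\tfrac12(1\pm h),\qquad
 \Gamma^\sharp=\Gamma+(\pi_++X^{-1}\pi_-)(\Gamma\cap h\Gamma).
$$
Then $Xh$ preserves $\Gamma^\sharp$. With $\Gamma_1=Y\Gamma+t\Gamma$ and
$\Gamma_2=\Gamma\cap tX^{-1}\Gamma$, we have
\begin{align*}
 \rk_{\Gamma^\sharp}(Uh)\ge{}&
 \bigl(\rk_{\Gamma+h\Gamma}(U)+\rk_{\Gamma\cap h\Gamma}(U)-\rk_\Gamma(U)\bigr)
 +\rk_{\Gamma_2}(Y)\\
 &+\bigl(\rk_{\Gamma_1}(X)-\rk_\Gamma(X)\bigr)-2\rk^{(2)}_\Gamma(XY).
\end{align*}
\end{lemma}

\begin{proof}
Let $W_\pm=\Gamma\cap\pi_\pm V((t))$ and $Q_\pm=\pi_\pm\Gamma$. Then
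$$
 \Gamma\cap h\Gamma=W_+\oplus W_-,\qquad \Gamma+h\Gamma=Q_+\oplus Q_-,\qquad
 \Gamma^\sharp=\Gamma+X^{-1}W_-.
$$
For $v\in\Gamma$, the element $w=t^{2a}(h-1)v$ lies in $W_-$, and
\begin{equation}\label{eq:act}
 Xhv=Xv+X^{-1}w.
\end{equation}
Also $Xh(X^{-1}W_-)=W_-$. Hence $Xh$ preserves $\Gamma^\sharp$.

Since $W_-\subseteq X^{-1}W_-$, there are exact sequences
$$
 0\to W_\mp\to\Gamma\to Q_\pm\to0,\qquad
 0\to X^{-1}W_-\to\Gamma^\sharp\to Q_+\to0.
$$
They stay exact modulo $t$, because $t$ is injective on $Q_\pm$. The image of $Uh$
on $\overline{\Gamma^\sharp}$ projects onto $U\overline{Q_+}$. Use multiplication
by $X$ to identify the kernel of this projection with
$\overline{W_-}\subseteq\overline\Gamma$. The part of the image lying in the kernel
contains $U\overline{W_-}$. By \eqref{eq:act} it also contains $Y\ker X$, where
$\ker X$ is taken in $\overline\Gamma$. As
$U\overline{W_-}\subseteq X\overline\Gamma$, we obtain
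\begin{equation}\label{eq:tri}
 \rk_{\Gamma^\sharp}(Uh)\ge\rk_{Q_+}(U)+\rk_{W_-}(U)+\dim(Y\ker X)
 -\dim(X\overline\Gamma\cap Y\overline\Gamma).
\end{equation}
We have $\rk_{Q_-}(U)+\rk_{W_+}(U)\le\rk_\Gamma(U)$. So the first two terms in
\eqref{eq:tri} sum to at least the first bracket in the statement.

For the third term, note that $\Gamma_2/t\Gamma=\ker X$, and hence
$$
 \rk_{\Gamma_2}(Y)=\dim(Y\ker X)+[(Y\Gamma_2\cap t\Gamma)+t\Gamma_2:t\Gamma_2].
$$
Multiplication by $X$ embeds $t\Gamma/t\Gamma_2$ in $t\Gamma/t^2\Gamma$. It sends
the last quotient into the kernel of $t$ on $(XY\Gamma+t^2\Gamma)/t^2\Gamma$. That
kernel has the same dimension as the cokernel, namely $\rk^{(2)}_\Gamma(XY)$. Thus
$$
 \dim(Y\ker X)\ge\rk_{\Gamma_2}(Y)-\rk^{(2)}_\Gamma(XY).
$$
For the fourth term, use $X\Gamma_1=XY\Gamma+tX\Gamma$ and
$t\Gamma_1\supseteq tXY\Gamma+t^2\Gamma$ to get
$$
 \rk_{\Gamma_1}(X)\le\rk^{(2)}_\Gamma(XY)+[X\Gamma+\Gamma_1:\Gamma_1]
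 =\rk^{(2)}_\Gamma(XY)+\rk_\Gamma(X)-\dim(X\overline\Gamma\cap Y\overline\Gamma).
$$
Substituting these bounds in \eqref{eq:tri} proves the lemma.
\end{proof}

\subsection{Combining the bounds}\label{subsec:combine}

Put $e_i=t^{2a_i}\chi_i$. For $J\subseteq[k]$, let $\mathbf e_J$ be the list
$(e_i)_{i\in J}$, and let $\cE_J=\{e_T:T\subseteq J\}$.

Define lattices $\Lambda_I$ for $I\subseteq[k]$ recursively, starting with
$\Lambda_\emptyset=\Lambda$. If $j$ exceeds every element of $I$, put
\begin{equation}\label{eq:rec}
 X=t^{a_j}\chi_I,\qquad \Gamma'=\{1,e_j\}\{1,X\}\Lambda_I,\qquad
 \Lambda_{I\cup\{j\}}=(\Gamma')^\sharp,
\end{equation}
where $\sharp$ is formed with this $X$ and $h=\chi_j$. Then $\Lambda_I$ is given by
a formula of size $12^{|I|}$ that depends only on $(\chi_i,a_i)_{i\in I}$. Define
$$
 g(J)=p_\Lambda(\mathbf e_J),\qquad
 q_j(I)=p_{\Lambda_I}\bigl(\mathbf e_{[j]\setminus I},\,t^{a_j}\chi_I\bigr),\qquad
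 f_j(I)=\E\bigl[g([j]\setminus I)-q_j(I)\bigr]
$$
for $I\subseteq[j]$, with the convention $q_0(\emptyset)=0$. Thus
$f_0(\emptyset)=1$. Informally, $f_j(I)$ is the probability that the blocks in
$[j]\setminus I$ are hard while the product $\chi_I$ is easy. We prove three
estimates.

\paragraph{The numbers $f_k(I)$ have bounded sum.}
F/ix $I\subseteq[j-1]$, and put $J=[j-1]\setminus I$ and $J'=J\cup\{j\}$. With $X$
and $\Gamma'$ as in \eqref{eq:rec}, apply Lemma~\ref{lem:xor} to
$\Gamma=\cE_J\Gamma'$, $h=\chi_j$ and $\vartheta=e_J$. We evaluate its terms by
Lemma~\ref{lem:cross}, with $a_j$ as the common parameter.
\begin{itemize}
\item Take $(\alpha,\beta)=(I\cup\{j\},J)$, $\cE=\cE_J$ and $u=h$. By
\eqref{eq:c0}, $[\Gamma^\sharp:\cE_J\Lambda_{I\cup\{j\}}]\approx0$. So
\eqref{eq:lip} gives
$\rk_{\Gamma^\sharp}(Uh)\approx2^{-|J|-1}q_j(I\cup\{j\})$.
\item Take $(\alpha,\beta)=(I\cup J,\{j\})$, $\cE=\{1,e_j\}$, $u=t^{-1}U$ and
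$v=h$. By \eqref{eq:c2}, each of the three ranks of $U$ is
$\approx2^{-|J|-1}p_{\Lambda_I}(\mathbf e_J,X)$. By monotonicity,
$p_{\Lambda_I}(\mathbf e_J,X)\ge q_{j-1}(I)$.
\item Take $(\alpha,\beta)=(I,J')$, $\cE=\cE_{J'}$ and $v=t^{-1}Y$. With
$u=tX^{-1}$, equation \eqref{eq:c1} gives
$\rk_{\Gamma_2}(Y)\approx2^{-|J|-1}g(J')$. With $u=t^{-1}X$, equation
\eqref{eq:c2} gives $\rk_{\Gamma_1}(X)\approx\rk_\Gamma(X)$.
\end{itemize}
By \eqref{eq:shift} and monotonicity, $2^{|J|+2}\rk_\Gamma^{(2)}(XY)$ is at most
the value of $q_j(I)$ when every $a_i$ with $i\in J'$ is lowered by one. This
shift leaves $\Lambda_I$ unchanged, and it changes the distribution of the $a_i$
by at most $k/B_0$ in total variation. Since $0\le q_j(I)\le2^{k+1}$, multiplying
the inequality of Lemma~\ref{lem:xor} by $2^{|J|+1}$ gives
$$
 \E\,q_j(I\cup\{j\})\ge\E\bigl[q_{j-1}(I)+g(J')-q_j(I)\bigr]
 -O(2^k\delta)-2^{k+1}k/B_0.
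$$
In other words, $f_j(I\cup\{j\})+f_j(I)\le f_{j-1}(I)$ up to the same error.
There are fewer than $2^k$ pairs $(j,I)$, so
\begin{equation}\label{eq:sum}
 \sum_{I\subseteq[k]}f_k(I)\le\frac54+O(4^k\delta).
\end{equation}

\paragraph{The approximation bounds each $f_k(I)$ from below.}
Put $J=[k]\setminus I$, $X=t^{a_k}\chi_I$ and $\Gamma=\cE_J\{1,X\}\Lambda_I$. For
$E\subseteq\Omega$ define $\omega(E)=\rk_{1_E\Gamma}(e_J)$. Then
$\omega(\emptyset)=0$ and $\omega(E)\le\omega(\Omega)$.

After repeated factors are cancelled, $\chi_I$ is a product over at most $k$
distinct blocks. Let $L_1,\ldots,L_M$ be the translates evaluated on those blocks,
and let $E_i=\{L_i\ne\chi_I\}$. Since $a_k>B$ and $\Gamma$ is admissible, $X$ and
$t^{a_k}(\chi_I-L_i)$ induce the same map on $\overline\Gamma$. The latter factors
through $1_{E_i}\Gamma$ and commutes with $e_J$. Hence
$$
 \rk_\Gamma(e_JX)\le\omega(E_i)\qquad(1\le i\le M).
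$$

Consider a partition of $\Omega$ into at most three sets $E$, each a fixed Boolean
combination of the $E_i$. The lattice $\bigoplus_E1_E\{1,X\}\Lambda_I$ is a sum of
three sign multiples of $\{1,X\}\Lambda_I$. Applying \eqref{eq:c1} with
$(\alpha,\beta)=(I,J)$, $\cE=\cE_J$ and $v=t^{-1}e_J$ shows that
$$
 \sum_E\omega(E)\approx2^{-|J|}g(J).
$$
Comparing partitions into two and three sets, we see that $\omega$ is additive on
two disjoint sets, up to expected error $O(\delta)$. So, up to such an error,
replacing two sets by their union and intersection preserves the sum of their
$\omega$-values.

Sort $E_1,\ldots,E_M$ into a chain by a fixed sequence of at most $M^2$ such
replacements. This uses $O(M^2)$ partitions. By \eqref{eq:translates}, at most
$(1-\varepsilon)M/2$ sets of the chain are nonempty. Therefore
$$
 \E\rk_\Gamma(e_JX)\le\frac{1-\varepsilon}2\,2^{-|J|}\,\E g(J)+O(M\delta),
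$$
which says that
\begin{equation}\label{eq:each}
 f_k(I)\ge\varepsilon\,\E g([k]\setminus I)-O(2^kM\delta).
\end{equation}

\paragraph{The numbers $g(J)$ have exponentially large sum.}
For $5B\le b\le2Bn$, put
$\Gamma_b=\sum_{T\subseteq[k]}t^{b|T|}\chi_T\Lambda$. Pass from $\Gamma_b$ to
$\Gamma_{b-1}$ by lowering the exponent for one block at a time. Equation
\eqref{eq:c1} with $\beta=\{j\}$, $\cE=\{1,t^b\chi_j\}$ and $v=t^{b-1}\chi_j$
shows that step $j$ has index
$\approx\partial_\Lambda(t^{b-1}\chi_j)-\partial_\Lambda(t^b\chi_j)$. Our list
includes these tests for every $b$ in the range. For the $b$ supplied by
Lemma~\ref{lem:single}, we obtain
$$
 \E[\Gamma_{b-1}:\Gamma_b]\ge\rho k-O(k\delta)\ge3\rho k/4,
$$
where we used $\rho=\Omega(1/n)$.

Let $s=\lfloor\rho k/2\rfloor$. The lattice $t^{-s}\Gamma_b$ has index $s$ over
$\Gamma_b$, and it contains every term of $\Gamma_{b-1}$ with $|T|\le s$. For a
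larger $T$, put $\vartheta=t^{b|T|}\chi_T$ and
$\Gamma^*=\sum_{T'\subseteq T}t^{b|T'|}\chi_{T'}\Lambda\subseteq\Gamma_b$.
Adjoining the term for $T$ increases the index by at most
$$
 [t^{-k}\vartheta\Gamma^*+\Gamma^*:\Gamma^*]
 =\sum_{e=1}^k\rk^{(e)}_{\Gamma^*}(\vartheta)\le k\,2^{-|T|}g(T).
$$
Here we used \eqref{eq:shift}, monotonicity, and $b-k\ge4B\ge2a_i$. Thus
$3\rho k/4\le s+k2^{-s}\sum_T\E g(T)$, and so
\begin{equation}\label{eq:large}
 \sum_{T\subseteq[k]}\E g(T)\ge\frac\rho4\,2^{\lfloor\rho k/2\rfloor}.
\end{equation}

Since $4^kM\delta=O(n^{-4})$, equations \eqref{eq:sum}, \eqref{eq:each} and
\eqref{eq:large} give
$$
 \varepsilon\cdot\frac\rho4\,2^{\lfloor\rho k/2\rfloor}\le2.
$$
This is \eqref{eq:goal}, and Theorem~\ref{thm:main} follows.\qed

\paragraph{Comparison with earlier arguments.}
Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola~\cite{CHLLTV26} recently proved
an XOR lemma for polynomials. It improves Smolensky's bound~\cite{Smo87} for the
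correlation of parity with degree-$d$ polynomials over $\F_3$ to
$\exp(-\Omega(n/d^2))$. Theorem~\ref{thm:main} is an analogue with $\log r$ in
place of $d$, and Lemma~\ref{lem:xor} is modeled on their result. For polynomials,
the degree filtration is a tensor product over the blocks. The lattice
$\Lambda_0$ has no evident product structure, and Lemma~\ref{lem:decouple}
provides a substitute. Its martingale argument is related to correlation
rounding~\cite{BRS11}. The geometric estimates in the next section follow the
rank and support estimates of OpenAI and of~\cite{CQW26}. Pairing two tensors at
the center of a rectangle is an idea of OpenAI (see~\cite[Section~1.4]{Tom26}),
and we pass between $H_\nu$ and the swap as Wunderlich does~\cite{Wun26}.

\section{Proof of Lemma~\ref{lem:lattice}}\label{sec:exist}

A tensor on a finite set $S$ of points in the Euclidean plane has one
finite-dimensional factor at each point. A \emph{wire} of size $q$ between two
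points is the identity matrix of order $q$, with one index at each end. Let
$\Delta(S)$ be half the perimeter of the convex hull of $S$. For a segment, this
is its length.

\begin{theorem}[OpenAI~\cite{Ope26}, in the form stated in {\cite[Theorem~2.1]{CQW26}}]
\label{thm:plane}
Let $F$ be algebraically closed. For every finite planar set $S$ with $|S|\ge2$
there is a nonnegative function $\Phi_S$ on tensors on $S$ that is additive on
direct sums, multiplicative on tensor products, and nonincreasing under linear
maps on individual factors. These functions can be chosen so that the
\emph{price} $\mathsf P=\Delta(S)\log\Phi_S$ is unchanged by adding an unused
point, and a wire of size $q$ between $x$ and $y$ has price $|x-y|\log q$.
\end{theorem}

A sum of tensors is a local image of their direct sum, so $\Phi_S$ is subadditive.
It is also monotone under \emph{degeneration}. Indeed, suppose that local maps
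with entries in $F[\theta,\theta^{-1}]$ send $T'$ to $T+O(\theta)$. By
interpolation, $T^{\otimes j}$ is a sum of $O(j)$ local images of
$T'^{\otimes j}$, where the constant depends on the maps. Letting $j\to\infty$
gives $\Phi_S(T)\le\Phi_S(T')$.

In this section, products of operators are compositions. Put
$$
 q=2^\nu,\qquad \cA=\End(F^G\otimes F^G),\qquad \gamma=2^{-122},\qquad \eta=\gamma/4.
$$
Let $\Sigma\in\cA$ swap the two factors. Fix a subspace $\cV\subseteq\End(F^G)$
with $\log\dim\cV\le\sqrt\nu/20$, and put $\cS=\End(F^G)\otimes\cV$. Let
$\mathbf s$ and $\mathbf a$ be row vectors listing bases of $\cS$ and $\cA$. The
hypothesis of Lemma~\ref{lem:lattice} ensures $\nu\ge10^6$.

For matrices $X,Y$ over $\cA$, write $X\preceq Y$ if $UYU'=X+O(\theta)$ for some
$U$ over $\cA[\theta,\theta^{-1}]$ and $U'$ over $F[\theta,\theta^{-1}]$. This
relation respects block diagonal sums $\oplus$. It is transitive, as one sees by
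substituting a high power of $\theta$ in the inner relation.

\subsection{A geometric obstruction}

\begin{lemma}\label{lem:obstruction}
There is no positive integer $j$, with $\gamma j$ an integer, for which
$(1,\Sigma)^{\oplus j}\preceq\mathbf s^{\oplus j}\oplus\mathbf a^{\oplus2\gamma j}$.
\end{lemma}

\begin{proof}
Let $w=10/\sqrt\nu$ and take the points
$$
 x=(0,0),\quad y=(w,0),\quad x'=(0,2),\quad y'=(w,2),\quad o=(w/2,1).
$$
Each corner is at distance $D=\sqrt{1+w^2/4}$ from $o$. A matrix
$X\in\cA^{u\times v}$ is a linear map from $F^v\otimes F^G\otimes F^G$ to
$F^u\otimes F^G\otimes F^G$. Make it a tensor $T_X$ by placing the whole output at
$o$, the first two input factors at $x$, and the last input factor at $y$.

Take $T_{(1,\Sigma)}$ and its mirror copy on $o,x',y'$, and contract their factors
at $o$. The result is the operator
$\left(\begin{smallmatrix}1&\Sigma\\\Sigma&1\end{smallmatrix}\right)$ from $x,y$
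to $x',y'$. Its diagonal and off-diagonal parts are products of wires, with prices
$2+4\nu$ and $2+4\nu D$ respectively. These prices differ by more than $44$, and
the rectangle has $\Delta=2+w$. By subadditivity, the whole operator has price at
least $4\nu D+1.98$. Hence one of the two copies has price at least $2\nu D+0.99$.
The rest of the proof is the same for either triangle, so assume it is the copy on
$o,x,y$. Tensoring with a wire of size $j$ between $o$ and $x$ gives
\begin{equation}\label{eq:price}
 \mathsf P\bigl(T_{(1,\Sigma)^{\oplus j}}\bigr)\ge P_0+0.99,\qquad P_0=D\log(jq^2).
\end{equation}

The relation in the statement would give
$(1,\Sigma)^{\oplus j}+O(\theta)=U_1X_1+U_2X_2$. Here $X_1$ is a $j\times2j$
matrix over $\cS[\theta,\theta^{-1}]$, and $X_2$ is a $2\gamma j\times2j$ matrix
over $\cA[\theta,\theta^{-1}]$. The maps $U_1,U_2$ are local at $o$.

Expanding $X_1$ in a basis of $\cV$ shows that $T_{X_1}$ is a local image of three
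wires: size $jq$ on $ox$, size $q$ on $oy$, and size $\dim\cV$ on $xy$. Their
total price is at most $P_0+1/2$.

Let $z$ be the midpoint of $ox$. Applying $X_2$ at $z$ shows that $T_{X_2}$ is a
local image of three wires: size $2jq$ on $xz$, size $q$ on $yz$, and size
$2\gamma jq^2$ on $zo$. Since $|y-z|\le1/2+9w^2/16$, their total price is at most
$$
 P_0+\tfrac12\log(4\gamma)+\tfrac9{16}\nu w^2\le P_0-3.
$$

Thus $T_{(1,\Sigma)^{\oplus j}}$ is a degeneration of the direct sum of these two
products of wires. The points $o,x,y,z$ have $1\le\Delta\le1.01$. Comparing with
\eqref{eq:price} gives
$$
 1.9<2^{0.99/\Delta}\le2^{1/(2\Delta)}+2^{-3/\Delta}<1.7,
$$
a contradiction.
\end{proof}

\subsection{From the obstruction to a dimension function}

\begin{lemma}\label{lem:dimension}
There is a class of spaces as in Section~\ref{sec:lattice}, containing a space $V$
with an action of $\cA$ and a subspace $V_0\subseteq V$, such that
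$$
 \dim V=1,\qquad \dim(V_0+\Sigma V_0)\ge\dim(\cS V_0)+\gamma.
$$
\end{lemma}

\begin{proof}
Identify $X$ and $Y$ when $X\preceq Y\preceq X$. The classes form a commutative
monoid under $\oplus$. Tensor its Grothendieck group with $\mathbb Q$, and let
$\mathcal C$ be the cone generated by $[Y]-[X]$ for $X\preceq Y$. A matrix $X$ with
$u$ rows satisfies $0\preceq X\preceq\mathbf a^{\oplus u}$.

The element $\xi=[\mathbf s]+\gamma[\mathbf a]-[(1,\Sigma)]$ is not in
$\mathcal C$. Otherwise, clearing denominators would give
$$
 (1,\Sigma)^{\oplus j}\oplus Z\preceq
 \mathbf s^{\oplus j}\oplus\mathbf a^{\oplus\gamma j}\oplus Z
$$
for some $j$ and $Z$. By iteration, the same would hold for every multiple of $j$,
with the same $Z$. For a large multiple we have
$Z\preceq\mathbf a^{\oplus\gamma j}$, contradicting Lemma~\ref{lem:obstruction}.

It follows that $\xi'\mapsto\inf\{c:c[\mathbf a]-\xi'\in\mathcal C\}$ is a finite
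sublinear function that is nonnegative at $-\xi$. By Hahn--Banach, there is a
real-valued function $\varrho$ on matrices, additive under $\oplus$ and monotone
under $\preceq$, with
\begin{equation}\label{eq:state}
 \varrho(\mathbf a)=1,\qquad \varrho(1,\Sigma)\ge\varrho(\mathbf s)+\gamma.
\end{equation}

Let $\cB=\left(\begin{smallmatrix}F&0\\\cA&\cA\end{smallmatrix}\right)
\subseteq\cA^{2\times2}$. The columns of $\mathsf G=(1)\oplus\mathbf a$ form an
$F$-basis of the $\cB$-module $F\oplus\cA$. For $Z\in\cB^{u\times v}$ put
$\mathsf r(Z)=\varrho(Z\mathsf G^{\oplus v})$. We have
$Z\mathsf G^{\oplus v}=\mathsf G^{\oplus u}U'$ for a matrix $U'$ over $F$.
Consequently
$$
 \mathsf r(ZZ')\le\min\{\mathsf r(Z),\mathsf r(Z')\},\qquad
 \mathsf r(Z)+\mathsf r(Z')=\mathsf r(Z\oplus Z')
 \le\mathsf r\begin{pmatrix}Z&*\\0&Z'\end{pmatrix}.
$$
For the last inequality, scale the first block row by $\theta$ and the first block
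column by $\theta^{-1}$. Up to normalization, these are the axioms of a Sylvester
matrix rank function.

We now use the standard correspondence with module rank functions
(\cite{Mal80}, \cite[Chapter~7]{Sch85}). It says that
$$
 \mathsf d(\cB^v/\cB^uZ)=v\,\mathsf r(1)-\mathsf r(Z)
$$
is well defined on finitely presented left $\cB$-modules, is additive on direct
sums, and satisfies $\mathsf d(M_2)\le\mathsf d(M_1)+\mathsf d(M_3)$ whenever
$M_1\to M_2\to M_3\to0$ is exact.

Our spaces are the coherent functors on these modules~\cite{Aus66}. These are the
functors $\mathsf F$ with a resolution
$$
 0\to\Hom(M_3,-)\to\Hom(M_2,-)\to\Hom(M_1,-)\to\mathsf F\to0
$$
arising from such an exact sequence. They are closed under finite direct sums and
pointwise kernels and cokernels, and the representable functors are projective.
As in~\cite{CB92}, set
$$
 \dim\mathsf F=\mathsf d(M_1)-\mathsf d(M_2)+\mathsf d(M_3)\ge0.
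$$
This is well defined by Schanuel's lemma, and it is additive by the horseshoe
lemma.

For a variable module $M$, the kernel of $Z:M^v\to M^u$ is
$\Hom(\cB^v/\cB^uZ,M)$. So the image functor of $Z$ has dimension $\mathsf r(Z)$.
Let $V$ and $V_0$ be the image functors of the matrix units $e_{22}$ and $e_{21}$
of $\cB$. Then $\dim V=\varrho(\mathbf a)$, and
$\dim\sum_iX_iV_0=\varrho(X)$ for every row $X=(X_i)$ over $\cA$. The lemma
follows from \eqref{eq:state}.
\end{proof}

\subsection{Constructing the lattice}

Identify $F^\Omega$ with the diagonal operators in $\cA$. Matrix units give
isomorphisms between the spaces $1_{\{z\}}V$ for $z\in\Omega$, so any $V$ from
Lemma~\ref{lem:dimension} has $\dim(1_EV)=|E|/|\Omega|$.

Regard each member of the given family as a space of diagonal operators on $F^G$.
Give its elements weight $i$, where $i\ge1$ is least such that its dimension is at
most $2^{di}$. Also give weight $1$ to the Walsh--Hadamard transform
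$\mathsf H\in\End(F^G)$. Let $\cV_j$ be the span of all products of total weight
at most $j$, including the empty product, and put $\cS_j=\End(F^G)\otimes\cV_j$.

The generators of weight $i$ span a space of dimension at most $2^{3di}$. There
are $2^j$ sequences of positive weights with sum at most $j$. Hence
$\dim\cV_j\le2^{4dj}$. So for $J=\lfloor\sqrt\nu/(80d)\rfloor$ we may apply
Lemma~\ref{lem:dimension} with $\cS=\cS_J$. Recalling that $R=BJ$, define
$$
 \Lambda_0=\sum_{0\le j<J}t^{Bj}(\cS_jV_0)[[t]]+t^RV[[t]].
$$
Property (a) holds because $t^RV[[t]]\subseteq\Lambda_0\subseteq V[[t]]$. A matrix
as in (b) acts by an element of $\cS_i$, and $\cS_i\cS_j\subseteq\cS_{i+j}$, which
proves (b).

For $0\le i<R$, the coefficient space of $t^i$ in $\Lambda_0$ lies between $V_0$
and $\cS_JV_0$. Adjoining its image under $\Sigma$ raises its dimension by at
least $\gamma$. Therefore $\partial_{\Lambda_0}(\Sigma)\ge\gamma R$.

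Let $\mathsf D\in\cA$ be the diagonal operator given by $H_\nu$. Its conjugates by
$1\otimes\mathsf H$ and $\mathsf H\otimes1$ act on the standard basis by
$(x,y)\mapsto(x,x+y)$ and $(x,y)\mapsto(x+y,y)$. Applying the first, then the
second, then the first again gives $\Sigma$. For invertible $Z,Z'\in\cA$,
$$
 \partial_{\Lambda_0}(ZZ')\le[\Lambda_0+Z\Lambda_0:\Lambda_0]
 +[Z\Lambda_0+ZZ'\Lambda_0:Z\Lambda_0]
 =\partial_{\Lambda_0}(Z)+\partial_{\Lambda_0}(Z').
$$
Since $\mathsf H^{-1}$ is a scalar multiple of $\mathsf H$, we have
$\partial_{\Lambda_0}(\mathsf H^{\pm1}\otimes1)=0$ and
$\partial_{\Lambda_0}(1\otimes\mathsf H^{\pm1})\le B$. It follows that
$\gamma R\le3\partial_{\Lambda_0}(\mathsf D)+4B$. The hypothesis on $d$ gives
$J\ge16/\gamma$, so $\partial_{\Lambda_0}(\mathsf D)\ge\gamma R/4=\eta R$. This is
(c).\qed

\section{Proof of Proposition~\ref{prop:upper}}\label{sec:upper}

Split the coordinates into $k=O(n/\log^2r)$ blocks of length at most
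$c'\log^2r$, where $c'>0$ is a small constant. On each block take the
approximation $A$ over $\F_3$ from Subsection~\ref{subsec:blocks} with error at
most $1/4$. The entrywise polynomial $A+1-A^2$ replaces its zeros by ones. For
small $c'$, this gives sign matrices $A_1,\ldots,A_k$, each of rank at most
$r^{1/8}$. Viewing signs as real numbers, independence of the blocks gives
$$
 \E[H_nA_1\cdots A_k]\ge2^{-k}.
$$

Let $\omega=e^{2\pi\mathrm i/3}$. We have
$A_i=(\omega^{A_i}-\omega^{-A_i})/(\mathrm i\sqrt3)$ entrywise. Expanding the
product, we find a matrix $S=\sum_i\pm A_i$ over $\F_3$ with
$|\E[H_n\omega^S]|\ge(\sqrt3/4)^k$. Hence some $a\in\F_3$ satisfies
$$
 \bigl|\E[H_n1_{\{S=a\}}]\bigr|\ge\tfrac13(\sqrt3/4)^k.
$$
This indicator is the average of the sign matrices $1$ and $2\cdot1_{\{S=a\}}-1$.
So one of them, possibly negated, has advantage $2^{-O(k)}$. Over $\F_3$ the second
equals $1-2(S-a)^2$, so both have rank at most $1+(nr^{1/8}+1)^2\le r$.\qed

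\section*{AI Disclosure}

This paper was produced by an AI system. Its proofs have not been refereed or
checked in a proof assistant.

\begin{thebibliography}{CHL+26}
\small

\bibitem[Alm26]{Alm26}
J.~Alman. Superlogarithmic-rank matrix rigidity for the Walsh--Hadamard
transform. arXiv:2608.06592, 2026.

\bibitem[AL25]{AL25}
J.~Alman and J.~Liang. Low rank matrix rigidity: tight lower bounds and hardness
amplification. arXiv:2502.19580, 2025.

\bibitem[AW15]{AW15}
J.~Alman and R.~Williams. Probabilistic polynomials and Hamming nearest
neighbors. In \emph{FOCS}, 2015.

\bibitem[AW17]{AW17}
J.~Alman and R.~Williams. Probabilistic rank and matrix rigidity. In
\emph{STOC}, 2017.

\bibitem[Aus66]{Aus66}
M.~Auslander. Coherent functors. In \emph{Proceedings of the Conference on
Categorical Algebra}. Springer, 1966.

\bibitem[BRS11]{BRS11}
B.~Barak, P.~Raghavendra and D.~Steurer. Rounding semidefinite programming
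hierarchies via global correlation. In \emph{FOCS}, 2011.

\bibitem[CQW26]{CQW26}
Y.~Cao, H.~Qi and H.~Wang. Separating $\mathrm{PH}^{cc}$ from
$\mathrm{PSPACE}^{cc}$ via Walsh--Hadamard rigidity. arXiv:2612.21418, 2026.

\bibitem[Cha26]{Char26}
\emph{CharRigid: explicit superlogarithmic matrix rigidity over finite fields}.
arXiv:2612.18599, 2026.

\bibitem[CHL+26]{CHLLTV26}
E.~Chattopadhyay, P.~Hatami, C.~H. Lee, S.~Lovett, A.~Tal and E.~Viola.
Exponential correlation bounds for polynomials. arXiv:2609.28839, 2026.

\bibitem[CL21]{CL21}
L.~Chen and X.~Lyu. Inverse-exponential correlation bounds and extremely rigid
matrices from a new derandomized XOR lemma. In \emph{STOC}, 2021.

\bibitem[CB92]{CB92}
W.~Crawley-Boevey. Modules of finite length over their endomorphism rings. In
\emph{Representations of Algebras and Related Topics}. Cambridge University
Press, 1992.

\bibitem[HV21]{HV21}
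X.~Huang and E.~Viola. Average-case rigidity lower bounds. In \emph{CSR}, 2021.

\bibitem[Mal80]{Mal80}
P.~Malcolmson. Determining homomorphisms to skew fields. \emph{Journal of
Algebra}, 64, 1980.

\bibitem[Ope26]{Ope26}
OpenAI. Euclidean geometry in the asymptotic spectrum of tensors. Preprint,
November 2026. The planar form is Theorem~2.1 of the companion preprint cited as
[Ope26b] by Cao, Qi and Wang.

\bibitem[Raz89]{Raz89}
A.~A. Razborov. On rigid matrices. Manuscript, in Russian, 1989.

\bibitem[Sch85]{Sch85}
A.~H. Schofield. \emph{Representations of Rings over Skew Fields}. Cambridge
University Press, 1985.

\bibitem[Smo87]{Smo87}
R.~Smolensky. Algebraic methods in the theory of lower bounds for Boolean circuit
complexity. In \emph{STOC}, 1987.

\bibitem[Tom26]{Tom26}
T.~S. Tomar. Lower bounds for inner product and Kronecker powers: composite
moduli, threshold gates, and linear circuits of every depth. arXiv:2612.00720,
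2026.

\bibitem[Val77]{Val77}
L.~G. Valiant. Graph-theoretic arguments in low-level complexity. In
\emph{MFCS}, 1977.

\bibitem[Wun12]{Wun12}
H.~Wunderlich. On a theorem of Razborov. \emph{Computational Complexity}, 21,
2012.

\bibitem[Wun26]{Wun26}
H.~Wunderlich. Inner product is hard for randomized PP protocols.
arXiv:2612.35214, 2026.

\end{thebibliography}

\end{document}
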